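\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=red]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\defproblem}[3]{\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textsc{#1}\\ \textbf{Input:} #2\\ \textbf{Question:} #3\end{minipage}}\medskip}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Ent}{Ent}

\title{Testing Graph Minors in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a deterministic Turing machine can decide whether a graph $H$ is a minor of an $n$-vertex graph using $f(H)+O(\log n)$ bits of work space, where the hidden constant is absolute. Hence every minor-closed class of graphs is in L. We deduce that \textsc{Disjoint Paths} is in L for each fixed number of terminals. The same method evaluates a monadic second-order sentence $\varphi$ on graphs of treewidth $k$ in space $f(k,\varphi)+O(\log n)$.
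\end{abstract}

\section{Introduction}
One may ask of a network whether it can be drawn on a given surface, whether it has small treewidth, or whether a few nodes meet all of its cycles. By the Graph Minor Theorem \cite{RS20}, each of these questions asks whether the network avoids a finite list of minors.

A \emph{model} of a graph $H$ in a graph $G$ consists of disjoint non-empty connected sets of vertices of $G$, one for each vertex of $H$, such that the sets of adjacent vertices are joined by an edge. These sets are the \emph{branch sets}, and $H$ is a \emph{minor} of $G$ if it has a model in $G$.

\defproblem{Minor Testing}{A graph $H$ and an $n$-vertex graph $G$.}{Is $H$ a minor of $G$?}

For fixed $H$, Robertson and Seymour \cite{RS13} solved this problem in cubic time. Their bound was improved to quadratic \cite{KKR} and then to almost linear \cite{KPS}. Much less is known about space. Planarity is in L (deterministic logarithmic space) \cite{AM,Reingold}, and so is embeddability in any fixed surface \cite{EK}. The logspace versions of the theorems of Bodlaender and Courcelle, due to Elberfeld, Jakoby and Tantau \cite{EJT}, settle the case of planar $H$. To the best of our knowledge, no logspace algorithm was known for general $H$.

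We count the bits on the work tape of a deterministic Turing machine with read-only input. Throughout, $f$ denotes a computable function, and constants hidden by $O(\cdot)$ do not depend on the parameters. We prove the following.

\begin{theorem}\label{thm:main}
\textsc{Minor Testing} can be solved in space $f(H)+O(\log n)$.
\end{theorem}

\begin{corollary}
Every minor-closed class of graphs is in \textup{L}.
\end{corollary}

The corollary follows by testing the finitely many excluded minors. The other main algorithmic result of \cite{RS13} also carries over.

\begin{theorem}\label{thm:paths}
For each fixed $k$, the following problem is in \textup{L}: given an undirected graph and distinct vertices $s_1,t_1,\dots,s_k,t_k$, decide whether there are vertex-disjoint paths joining $s_i$ to $t_i$ for $i=1,\dots,k$.
\end{theorem}

Our starting point is the logspace algorithm of Bodlaender, Groenland and Jacob \cite{BGJ} for \textsc{List Colouring} on trees. It follows a strict budget: a recursive call that shrinks the instance by a factor $F$ may leave only $O(\log F)$ bits behind. They meet this budget by storing positions in implicit lists and recomputing everything else. We meet the same budget on graphs for which no decomposition is available.

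They also ask when a width parameter can be separated from the factor $\log n$ in a space bound. In \cite{EJT} the two are multiplied, so the degree of the running time grows with the treewidth. We make the dependence additive, which gives logarithmic space and FPT time at once.

\begin{theorem}\label{thm:mso}
Given an $n$-vertex graph $G$, an integer $k$ and a monadic second-order sentence $\varphi$, which may quantify over sets of vertices and of edges, one can decide in space $f(k,\varphi)+O(\log n)$ whether $G$ has treewidth at most $k$ and, if so, whether $G$ satisfies $\varphi$.
\end{theorem}

For example, \textsc{Feedback Vertex Set} with solution size $k$ can be solved in space $f(k)+O(\log n)$, where earlier algorithms use $f(k)\log n$ \cite{EJT,EST}. For \textsc{List Colouring} we obtain the following.

\begin{corollary}\label{cor:list}
\textsc{List Colouring} can be solved in space $f(k,b)+O(\log n)$ on graphs of treewidth at most $k$ in which every vertex has at most $b$ colours in its list or fewer than $b$ neighbours.
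\end{corollary}

Our algorithm repeatedly replaces pieces of the graph by smaller equivalent pieces, an approach that goes back to \cite{ACPS,BH}. A related idea is to delete irrelevant vertices in many regions at once \cite{GKST}. The structure theory of minors enters Theorem~\ref{thm:main} through a bound of Baste, Sau and Thilikos \cite{BST} on the size of equivalent pieces. As in Reingold's algorithm \cite{Reingold}, all the intermediate graphs are explored with one pointer. We find the pieces by random walks, as in the partition oracles of \cite{HKNO,KSS}, and we process them with the interpolation technique of Cook and Mertz \cite{CM}. Our contribution is a round of replacements that shrinks the graph by a factor $F$ and can be simulated with $O(\log F)$ private bits.

Section~\ref{sec:prelim} collects background. Section~\ref{sec:warmup} reduces Theorem~\ref{thm:main} to a general statement and explains how memory is shared. That statement is proved in Section~\ref{sec:proof}. Sections~\ref{sec:tw} and~\ref{sec:paths} treat bounded treewidth and disjoint paths, and Section~\ref{sec:concl} lists open problems.

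\section{Preliminaries}\label{sec:prelim}
Graphs are finite and simple, and their vertices may carry labels from a finite set. Logarithms are binary. For a vertex set $U$, we write $N(U)$ for the set of its neighbours outside $U$, and $N[U]=U\cup N(U)$.

\subsection{Graphs with an excluded minor}
The first part of the next lemma is due to Mader \cite{Mader}. The second follows by applying the separator theorem of Alon, Seymour and Thomas \cite{AST} recursively.

\begin{lemma}\label{lem:sparse}
There is a computable $d=d(h)$ such that every $K_h$-minor-free graph $G$ has the following properties.
\begin{enumerate}[(i)]
\item $G$ is $d$-degenerate. Hence it has at most $d|V(G)|$ edges and at most $2^d|V(G)|$ non-empty cliques.
\item For every $s\geq1$, one can delete at most $d|V(G)|/\sqrt{s}$ vertices so that all components have at most $s$ vertices.
\end{enumerate}
\end{lemma}

We also need a form of the standard bound on the number of neighbourhoods.

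\begin{lemma}\label{lem:owner}
Let $G$ be $K_h$-minor-free and let $Z\subseteq V(G)$. Every non-empty set $S$ that is the neighbourhood of a component of $G-Z$ can be given an \emph{owner} in $S$ so that no vertex owns more than $d+2^d$ sets.
\end{lemma}
\begin{proof}
Take any family of such sets, and let $Z'$ be its union. Start with the edgeless graph $J$ on $Z'$ and consider the sets in turn. If the current set contains two vertices that are non-adjacent in $J$, join them. The final graph $J$ is a minor of $G$, because each edge is supplied by a different component of $G-Z$. Every set of the family either created an edge or is a clique of $J$. So the family has at most $(d+2^d)|Z'|$ members, and Hall's theorem gives the owners.
\end{proof}

\subsection{Boundaried graphs}
A \emph{boundaried graph} is a graph $C$ with an ordered \emph{independent} set $B$ of vertices, its \emph{boundary}. The other vertices are \emph{interior}. A \emph{context} is a graph $D$ that contains $B$, with the same labels, and is otherwise disjoint from $C$. A context may have edges inside $B$. We write $C\oplus D$ for the union of the two graphs.

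\begin{theorem}[Baste, Sau and Thilikos \cite{BST}]\label{thm:bst}
There is a computable function $g$ with the following property. Let $C$ be an $H$-minor-free boundaried graph with boundary $B\neq\emptyset$. Then there is a boundaried graph $C'$ with boundary $B$ and at most $g(H)|B|$ vertices such that, for every context $D$ with no edges inside $B$, the graph $H$ is a minor of $C\oplus D$ if and only if it is a minor of $C'\oplus D$.
\end{theorem}

In \cite{BST} this linear bound is stated for minimum-size representatives that exclude a clique minor, under an equivalence that treats all $H$ up to a given size at once. It applies here because a graph equivalent to $C$ is again $H$-minor-free.

\section{Warm up: replacing pieces and sharing memory}\label{sec:warmup}
\subsection{Compressible families}
We first isolate what the algorithm needs to know about a graph property.

\begin{definition}
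Let $(\cP_\kappa)$ be a family of isomorphism-closed classes of labelled graphs, indexed by a parameter $\kappa$ that also fixes the set of labels. The family is \emph{compressible} if the following hold for some computable $c=c(\kappa)$.
\begin{enumerate}[(C1)]
\item There are at most $c$ labels, and every graph in $\cP_\kappa$ is $K_c$-minor-free.
\item Given $\kappa$ and $G$, one can decide whether $G\in\cP_\kappa$ in space $c\,|V(G)|^{O(1)}$.
\item Given $\kappa$ and a boundaried graph $C$ with boundary $B$, one can compute in space $c\,|V(C)|^{O(1)}$ a boundaried graph $C'$ with boundary $B$ and $|V(C')|\leq|V(C)|$ such that
\[
C\oplus D\in\cP_\kappa\iff C'\oplus D\in\cP_\kappa\qquad\text{for every context }D.
\]
Moreover, if $C\oplus D\in\cP_\kappa$ for some $D$, then $|V(C')|\leq c(|B|+1)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:general}
If $(\cP_\kappa)$ is compressible, then one can decide in space $f(\kappa)+O(\log n)$ whether an $n$-vertex graph belongs to $\cP_\kappa$.
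\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:general}]
Adding a universal vertex to both $H$ and $G$ does not change the answer. Indeed, deleting one branch set from a model in the larger graph leaves a model in $G$ of a graph that contains $H$. Doing this three times, we may assume that $H$ has minimum degree at least three. For such $H$, subdividing an edge of a graph does not affect whether it has $H$ as a minor.

Let $\cP_H$ be the class of $H$-minor-free graphs. Condition (C1) is clear, and (C2) holds by exhaustive search. For (C3), call $C$ and $C'$ \emph{equivalent} if they give the same answer in every context.

It suffices to compare them in contexts with at most $|B|+|V(H)|$ vertices. To see this, take a model of $H$ in $C\oplus D$. Delete the unused vertices of $D-B$. As long as a vertex of $D-B$ has a neighbour in its own branch set, contract it into that neighbour. This leaves a context $D_0$ of the stated size such that $H$ is a minor of $C\oplus D_0$. Also $C'\oplus D_0$ is a minor of $C'\oplus D$. The same argument applies with $C$ and $C'$ exchanged.

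We can therefore find a smallest $C'$ equivalent to $C$ by exhaustive search within the required space. If some $C\oplus D$ is $H$-minor-free, then so is $C$, and Theorem~\ref{thm:bst} bounds $|V(C')|$. Contexts with edges inside $B$ are covered by subdividing these edges. If $B$ is empty, we apply the theorem with one arbitrary vertex of $C$ as the boundary.
\end{proof}

\subsection{The budget for one round}
The plan for Theorem~\ref{thm:general} is to cut the graph into small parts with small total boundary, replace all parts using (C3), and repeat. Only graphs in $\cP_\kappa$ have to shrink, so we may reject if a round makes too little progress.

The intermediate graphs are too large to store. Recomputing each one from its predecessor in the usual way costs $\Theta(\log n)$ bits per round. We will instead shrink the graph by a factor $F=(\log n)^{\Omega(1)}$ in each round, at a cost of $O(\log\log n)$ bits. There are then $O(\log n/\log\log n)$ rounds, and the total is $O(\log n)$.

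Within this budget, a round cannot store even one vertex. It also cannot store a part, which will have $F^{O(1)}$ vertices. We overcome the first obstacle by describing nearby vertices through short reversible \emph{addresses}. The next subsection deals with the second.

\subsection{Evaluating a function without storing its arguments}
Our algorithm consists of \emph{routines} that call one another. The \emph{frame} of a routine is the private memory that it keeps while waiting for a call to return. There is a common \emph{scratch area}, whose content is lost at every call. All routines also share one \emph{register} $R\in\mathbb{F}_\pi^r$, where $\pi$ is a prime with $r+1<\pi=O(r)$. A routine must work for any initial content of $R$ and must restore that content. In other words, $R$ is catalytic in the sense of \cite{BCKLS}. The following lemma is the interpolation step of Cook and Mertz \cite{CM}.

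\begin{lemma}\label{lem:cm}
Suppose that a routine returns the bit $y_i$ on request, for $1\leq i\leq r$, and that $\Phi\colon\{0,1\}^r\to\{0,1\}$ can be computed in space $S$. Then $\Phi(y)$ can be returned by a routine that calls the first one and uses a frame of $O(\log r)$ bits and $O(S+r)$ bits of scratch.
\end{lemma}
\begin{proof}
Let $\widehat\Phi$ be the multilinear extension of $\Phi$ over $\mathbb{F}_\pi$. It can be evaluated at $R$ in the scratch area by summing over $\{0,1\}^r$. Its degree is less than $\pi-1$, and $\sum_{\lambda\neq0}\lambda^e=0$ for $0<e<\pi-1$. Hence
\[
\sum_{\lambda\neq0}\widehat\Phi(\lambda\tau+y)=-\Phi(y)\qquad\text{for all }\tau\in\mathbb{F}_\pi^r.
\]
For each $\lambda\neq0$, we multiply $R$ by $\lambda$, add $y$ one coordinate at a time, and add $\widehat\Phi(R)$ to a running sum. We then subtract $y$ and divide $R$ by $\lambda$. The calls that supply the $y_i$ leave $R$ unchanged. The frame holds only $\lambda$, the index $i$, the sum and the current instruction.
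\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:proof}
Fix $\kappa$, write $\cP=\cP_\kappa$, and let $d=d(c+1)$ be as in Lemma~\ref{lem:sparse}. Set
\[
F=\lfloor(\log n)^\varepsilon\rfloor,\qquad T=F^{24},\qquad s=F^{115},\qquad M=F^{400}.
\]
The constant $\varepsilon>0$ is chosen so small that each of the finitely many quantities of size $F^{O(1)}$ below is at most $\sqrt{\log n}$. It does not depend on $\kappa$. We assume that $F$ exceeds a suitable computable function of $\kappa$. Otherwise $n$ is bounded in terms of $\kappa$, and (C2) solves the problem. The notation $O_\kappa(\cdot)$ hides a computable function of $\kappa$.

Sections~\ref{sub:darts}--\ref{sub:groups} define one round, which turns a graph $G$ into a graph $G'$. Here $n$ always refers to the original input. Section~\ref{sub:routines} implements the round, and Section~\ref{sub:alg} gives the algorithm.

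\subsection{Darts and words}\label{sub:darts}
Let $G^+$ be $G$ together with a universal vertex $\infty$, which has a label of its own. If $G\in\cP$, then $G^+$ is $K_{c+1}$-minor-free. A \emph{dart} is an ordered pair $(u,v)$ of adjacent vertices of $G^+$. It \emph{sits at} $u$ and \emph{points to} $v$. Let $m$ be the number of darts, so that $|V(G)|\leq m$. Darts and vertices have distinct \emph{names} of $O(\log n)$ bits, which we read as numbers. The darts at each vertex are cyclically ordered.

Let $\nu$ send a dart to the next dart at the same vertex, and let $\rho$ reverse a dart. A vertex is a \emph{hub} if it is $\infty$ or has degree greater than $F^5$. Let $\sigma(x)=\rho(x)$ if neither end of $x$ is a hub, and let $\sigma(x)=x$ otherwise. Our alphabet is
\[
\Gamma=\{\mathrm{id},\nu,\nu^{-1},\sigma\}.
\]
A word over $\Gamma$ acts as a permutation of the darts. We undo it by applying the inverse letters in reverse order, so returning from a walk needs no record of the darts visited.

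One short list of words can imitate random walks on all small graphs. Similar samples appear in \cite{HPV}.

\begin{lemma}\label{lem:words}
There are words $w_1,\dots,w_M\in\Gamma^T$, computable in space $F^{O(1)}$, with the following property. Interpret the four letters as arbitrary partial maps on $\{1,\dots,s\}$, choose $x,y$ in this set, and let $t\leq T$. Then the fraction of the $w_i$ whose first $t$ letters lead from $x$ to $y$ is within $1/(sT)$ of the corresponding fraction of all words.
\end{lemma}
\begin{proof}
There are $(s+1)^{4s}s^2(T+1)=\exp(O(F^{115}\log F))$ conditions. By Hoeffding's inequality, independent uniform words violate a given one with probability at most $2\exp(-2M/(sT)^2)=2\exp(-2F^{122})$. So a suitable list exists, and exhaustive search finds it.
\end{proof}

\subsection{Centres}
A \emph{seed} consists of an integer $0\leq t<T$, a prime $p$ between $\log^3n$ and $2\log^3n$, and $\alpha,\beta\in\mathbb{F}_p$. It takes $O(\log\log n)$ bits. Given a seed, let $u_i$ be the permutation defined by the first $t$ letters of $w_i$.

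The \emph{tokens} of a dart $x$ are the $M$ pairs $(y,j)$ with $1\leq j\leq|\{i:u_i(x)=y\}|$. The \emph{key} of $(y,j)$ is the integer $My+j$, and its \emph{rank} is $(\alpha(My+j)+\beta)\bmod p$. Take the token $(y,j)$ of $x$ of least rank, breaking ties by key. We call $\gamma(x)=y$ the \emph{centre} of $x$. This is a form of min-wise hashing \cite{Broder}. Since the $u_i$ are permutations, at most $M$ darts share a centre, and
\begin{equation}\label{eq:fibre}
\gamma(x)=\gamma(x')\quad\Longrightarrow\quad x'=u_j^{-1}(u_i(x))\text{ for some }i,j.
\end{equation}
A dart $x$ is \emph{cut} if $\gamma(x)\neq\gamma(\nu x)$ or $\gamma(x)\neq\gamma(\sigma x)$.

\begin{lemma}\label{lem:cut}
If $G\in\cP$, then for some seed at most $m/F^5$ darts are cut.
\end{lemma}
\begin{proof}
Let $A$ be the graph on the darts in which $x$ is joined to $\nu x$ and $\sigma x$. By Lemma~\ref{lem:sparse}, there is a set $X$ of at most $dm/F^{55}$ vertices such that all components of $G-X$ have at most $F^{110}$ vertices. Let $Y$ consist of the darts at non-hubs in $X$, together with every $s$th dart around each hub of degree greater than $s$. Every component of $A-Y$ has at most $s$ darts, and
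\[
|Y|\leq dm/F^{50}+2m/s\leq m/(2T^2).
\]

Choose a uniform dart $x_0$, and obtain $x_1,\dots,x_T$ by applying independent uniform letters. Each $x_i$ is uniform, so the walk meets $Y$ with probability at most $1/T$. Let $\mu_x^t$ be the distribution of $x_t$ given $x_0=x$. Below, $\|\cdot\|$ is the $\ell_1$-norm and $\E_x$ averages over all darts. We first use a standard entropy argument, as in \cite{BDKY}.

\begin{claim}
There is $t<T$ such that $\E_x\|\mu^t_x-\mu^t_{gx}\|=O(\sqrt{\log F}/F^{12})$ for every $g\in\Gamma$.
\end{claim}
\begin{proof}
Let $\eta_t=\Ent(x_t\mid x_0)$ denote the conditional Shannon entropy. Given $x_0$, there are at most $s$ possibilities for $x_T$ if the walk avoids $Y$, and at most $4^T$ otherwise. Hence $\eta_T\leq1+\log s+2$. As $\eta_0=0$, some $t<T$ satisfies $\eta_{t+1}-\eta_t\leq(\log s+3)/T$. By stationarity and the Markov property,
\[
\eta_{t+1}-\eta_t=\Ent(x_{t+1}\mid x_0)-\Ent(x_{t+1}\mid x_0,x_1)
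=\frac14\sum_{g\in\Gamma}\E_x\,\mathrm{KL}\bigl(\mu^t_{gx}\,\big\|\,\mu^{t+1}_x\bigr).
\]
The inequalities of Pinsker and Jensen give $\E_x\|\mu^t_{gx}-\mu^{t+1}_x\|=O(\sqrt{\log F/T})$ for every $g$. Since $\mathrm{id}\in\Gamma$, the triangle inequality proves the claim.
\end{proof}

Fix this $t$, and let $\widehat\mu_x$ be the distribution of $u_i(x)$ for uniform $i$.

\begin{claim}
$\E_x\|\widehat\mu_x-\mu^t_x\|\leq4/T$.
\end{claim}
\begin{proof}
Let $e_x$ be the probability that the walk from $x$ meets $Y$. We show that $\|\widehat\mu_x-\mu_x^t\|\leq2e_x+2/T$, which is trivial for $x\in Y$. For $x\notin Y$, let $Q$ be the component of $x$ in $A-Y$. Let $q$ and $\widehat q$ be the contributions to $\mu^t_x$ and $\widehat\mu_x$ from walks that stay in $Q$ for $t$ steps. Lemma~\ref{lem:words}, applied to the letters restricted to $Q$, gives $\|q-\widehat q\|\leq1/T$. The non-negative vectors $\mu_x^t-q$ and $\widehat\mu_x-\widehat q$ therefore have mass at most $e_x$ and $e_x+1/T$, respectively. Adding these three bounds and using $\E_xe_x\leq1/T$ proves the claim.
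\end{proof}

Now choose $p$, and then $\alpha$ and $\beta$, uniformly at random.

\begin{claim}
If $\|\widehat\mu_x-\widehat\mu_{x'}\|=\delta$, then $\Pr[\gamma(x)\neq\gamma(x')]\leq4\sqrt\delta+1/\log n$.
\end{claim}
\begin{proof}
Exactly $\delta M$ tokens belong to just one of $x$ and $x'$. We may assume that $0<\delta\leq1$. Then $\delta\geq1/M$, and at least $M/2$ tokens are common to both darts.

The difference of two distinct keys has $O(\log n)$ prime factors, and there are $\Omega(\log^3n/\log\log n)$ choices for $p$. As $M^2\leq\sqrt{\log n}$, the keys of all these tokens are distinct modulo $p$ except with probability $1/\log n$. Fix such a $p$. The ranks are then uniform and pairwise independent.

Call a rank \emph{low} if it is less than $\lceil p/(M\sqrt\delta)\rceil$. This has probability between $1/(M\sqrt\delta)$ and $2/(M\sqrt\delta)$. By the union bound, some non-common token has low rank with probability at most $2\sqrt\delta$. By Chebyshev's inequality, no common token has low rank with probability at most $2\sqrt\delta$. If neither event occurs, then $x$ and $x'$ select the same token.
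\end{proof}

Every letter is a permutation, so the first two claims give $\E_x\|\widehat\mu_x-\widehat\mu_{gx}\|=O(\sqrt{\log F}/F^{12})$ for $g\in\{\nu,\sigma\}$. By the third claim and Jensen's inequality, the expected number of cut darts is $O(m(\log F)^{1/4}/F^6)$. This is at most $m/F^5$.
\end{proof}

\subsection{Groups and the next graph}\label{sub:groups}
Fix any seed. Let $Z$ consist of the hubs and the vertices at which a cut dart sits. A \emph{piece} is a component of $G^+-Z$. All darts sitting in a piece have the same centre, so there are at most $M$ of them.

Replacing the pieces separately is not enough: in $K_{3,n}$, almost all of them are single vertices. We have to collect pieces with the same neighbourhood, although we cannot afford to remember a position in the adjacency list of a hub. We show that it suffices to collect those that are close together in some list. A similar idea is used in \cite{BH}.

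A \emph{window} is a maximal set of darts that sit at the same vertex of $Z$ and have the same centre. A piece \emph{meets} a window if a dart of the window points into the piece. A window is \emph{good} for a piece $K$ if it is met by $K$ and by at least $F^2$ pieces with neighbourhood $N(K)$. If $K$ has a good window, it \emph{chooses} the one containing the least dart.

A \emph{group} is the union of all pieces that have a given neighbourhood and choose a given window. A piece with no good window is a group by itself. A group $U$ has at most $M^2$ vertices, and $\infty\in N(U)\subseteq Z$.

Let $C_U$ be the boundaried graph with interior $U$, boundary $N(U)\setminus\{\infty\}$, and all edges of $G$ that have an end in $U$. Its vertices are numbered in the order of their names. Let $C'_U$ be the output of (C3) on $C_U$. We obtain $G'$ from $G$ by replacing every $C_U$ by $C'_U$.

\begin{lemma}\label{lem:shrink}
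For every seed, $G'\in\cP$ if and only if $G\in\cP$. If $G\in\cP$ and $m\geq F^5$, then for some seed $(G')^+$ has at most $m/F$ darts.
\end{lemma}
\begin{proof}
Distinct groups are disjoint and non-adjacent. So the replacements can be made one after another, and (C3) gives the first statement.

For the second, take the seed from Lemma~\ref{lem:cut}. There are at most $1+m/F^5$ hubs, so $|Z|\leq3m/F^5$. Around a vertex, the centre changes only at cut darts. Hence there are at most $4m/F^5$ windows.

Let $a$ be the number of groups. There are at most $m/F^2$ pairs $(W,S)$ such that the window $W$ is met by at least $F^2$ pieces with neighbourhood $S$, because each such pair accounts for $F^2$ darts of its own. This bounds the number of groups that chose a window.

To count the remaining groups, assign owners by Lemma~\ref{lem:owner}. A piece $K$ with no good window meets some window $W$ at the owner of $N(K)$, and we charge it to $(W,N(K))$. Each window occurs in at most $d+2^d$ charged pairs, and each pair is charged fewer than $F^2$ times. Therefore
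\[
a\leq\frac{m}{F^2}+F^2(d+2^d)\frac{4m}{F^5}=O_\kappa(m/F^2).
\]

Contracting one piece from each group shows that $G^+$ has a minor with $a+|Z|$ vertices and $\sum_U|N(U)|$ edges. Thus $\sum_U|N(U)|\leq d(a+|Z|)$. By (C3), the graph $(G')^+$ has at most
\[
|Z|+c\sum_U|N(U)|=O_\kappa(m/F^2)
\]
vertices. It is $K_{c+1}$-minor-free, so it has $O_\kappa(m/F^2)$ darts. This is at most $m/F$.
\end{proof}

\subsection{Moving through the next graph}\label{sub:routines}
Let $G_0$ be the input and let $G_{\ell+1}=G_\ell'$, where each round has its own seed. We only consider levels $\ell=O(\log n/\log\log n)$. The words and the seeds are kept in a part of the work tape that the routines only read.

We first specify the names and cyclic orders. In $G_0^+$, a dart is named by its two ends, and the darts at a vertex are ordered by name. Each dart of $(G')^+$ is assigned a \emph{host} among the darts of $G^+$.
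\begin{itemize}
\item A dart with both ends in $Z$ is its own host.
\item A dart from $z\in N(U)$ to the interior of $C'_U$ is hosted by the least dart from $z$ into $U$. This includes $z=\infty$.
\item A dart sitting in the interior of $C'_U$ is hosted by the least dart sitting in $U$.
\end{itemize}
The \emph{load} of a dart is the number of darts it hosts, which is at most $F^{O(1)}$. Order the darts with a common host lexicographically by the numbers of their ends in $C'_U$, with $\infty$ last. The $j$th dart hosted by $x$ is named $(x,j)$. A vertex $z\in Z$ is renamed $(z,0)$, and the $i$th interior vertex of $C'_U$ is named $(\min U,i)$. At a new vertex, darts are ordered by name. At a vertex of $Z$, they are ordered first by the old cyclic order of their hosts and then by $j$.

Names grow by $O(\log\log n)$ bits per round, so they always have $O(\log n)$ bits. There is one global \emph{pointer}, which holds the name of a dart. A routine at level $\ell$ acts on the prefix of the pointer that names a dart of $G_\ell^+$, and ignores the rest.

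\begin{lemma}\label{lem:routines}
At each level $\ell$ there are routines that
\begin{enumerate}[(a)]
\item apply $\nu$, $\nu^{-1}$ or $\rho$ to the pointer;
\item return the label, or a requested bit of the name, of the vertex at which the current dart sits;
\item return the load of the current dart, given the next seed.
\end{enumerate}
The routines in (b) and (c) restore the pointer. All of them use $O(\log n)$ bits of scratch, and their frames total $O((\ell+1)\log\log n)$ bits along any chain of calls.
\end{lemma}
\begin{proof}
At level $0$, parts (a) and (b) are computed from the input in the scratch area. Suppose that they are available for $G=G_\ell$. We construct (c) for $G$, and (a) and (b) for $G'$, using a bounded number of additional nested frames of $O(\log\log n)$ bits each.

\paragraph{Comparisons and centres.}
Suppose that we can apply two permutations and their inverses to the pointer. We can then compare the names of the two darts they reach, or of the vertices at which these sit. For each bit position, we go to the first dart, read the bit and return, and then do the same for the second dart. This needs only a position and a bounded number of bits.

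Comparing $x$ with $\nu^i(x)$ for $1\leq i\leq F^5$, and reading the label, tests whether $x$ sits at a hub. We can therefore apply $\sigma$, and hence every $u_i$ and $u_i^{-1}$.

The tokens of $x$ are the pairs $(u_i(x),j_i)$ for $1\leq i\leq M$, where $j_i$ is the number of $i'\leq i$ with $u_{i'}(x)=u_i(x)$. We find $j_i$ by comparisons, and we compute the rank while the pointer is at $u_i(x)$. Ranks have $O(\log\log n)$ bits, and keys are compared without being stored. So a loop over $i$ finds an index with $\gamma(x)=u_i(x)$. This lets us compare centres and recognise cut darts. Finally, we test whether a non-hub is in $Z$ by inspecting its at most $F^5$ darts.

\paragraph{The view.}
A \emph{step} is either $\rho$ or one of the permutations $u_j^{-1}u_i$. An \emph{address} is a sequence of at most eleven steps. It takes $O(\log\log n)$ bits, and we can both follow and undo it. The \emph{view} of $x$ is the following table.
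\begin{itemize}
\item For each address, it records the label of the vertex at which the dart reached from $x$ sits, and whether this vertex is in $Z$.
\item For each pair of addresses, it records how the names of the two darts compare, how the names of their vertices compare, and whether their centres are equal.
\end{itemize}
The view has a fixed length $r=F^{O(1)}$, and each of its bits can be returned by a routine as above. This $r$ is the length of the shared register.

\begin{claim}
If $x$ has an end in a group $U$, then its view determines $C_U$, with its numbering, and an address for every dart with an end in $U$.
\end{claim}
\begin{proof}
Suppose first that $x$ sits in a piece $K$. By \eqref{eq:fibre}, all darts sitting in $K$ are one step away, and their reversals are two steps away. The recorded comparisons and membership in $Z$ thus identify $K$ and $N(K)$.

Again by \eqref{eq:fibre}, the windows met by $K$ lie within three steps. Every piece meeting one of these windows has a dart within four steps, so it is identified, together with its neighbourhood, within six. Hence six steps determine the choice of $K$, and ten steps determine the choices of all these pieces. This identifies $U$ and all darts with an end in $U$. If $x$ only points into $U$, one initial reversal is needed.
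\end{proof}

\paragraph{The new routines.}
If both ends of $x$ are in $Z$, then its load is one and $\rho(x,1)=(\rho x,1)$. The label and name of its vertex are inherited.

Otherwise, from the view of $x$ we can run (C3) and find all hosts for the group. So the load of $x$ is a function of the view, and the following are functions of the view and $j$:
\begin{itemize}
\item an address for the host of $\rho(x,j)$, and the last field of the name of $\rho(x,j)$;
\item the label of the vertex at which $(x,j)$ sits, the last field of its name, and an address at which the rest of its name can be read.
\end{itemize}
These functions have $O(\log\log n)$ output bits and can be computed in space $F^{O(1)}$. We extend them by zero to invalid views, aborting any computation that exceeds its space bound or loops. Lemma~\ref{lem:cm} then evaluates them, one output bit at a time, with frames of $O(\log\log n)$ bits.

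To apply $\rho$, we follow the computed address and overwrite the last field of the pointer. To read a bit of a vertex name, we follow the computed address if necessary, read the bit and return.

It remains to apply $\nu$ to $(x,j)$. If $j$ is less than the load of $x$, we increase $j$. Otherwise, if $x$ sits outside $Z$, we reset $j$ to $1$, since $x$ hosts all the darts at the new vertex. If $x$ sits in $Z$, we apply the old $\nu$ repeatedly until we reach a dart of positive load, and set $j=1$. This loop may be long, but it needs no counter, and it stops at the latest on returning to $x$. The routine for $\nu^{-1}$ is symmetric.
\end{proof}

\subsection{Description of the algorithm}\label{sub:alg}
We first compute the words of Lemma~\ref{lem:words}. Then we do the following for $\ell=0,1,\dots$.
\begin{enumerate}
\item Count the number $m_\ell$ of darts of $G_\ell^+$. To do so, run through all strings $(x,j_1,\dots,j_\ell)$ of the right format. Such a string names a dart exactly when $x$ is a dart of $G_0^+$ and each $j_i$ lies between $1$ and the load of the preceding prefix.
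\item If $m_\ell<F^5$, write down $G_\ell$, numbering its vertices in the order of their names, and answer using (C2).
\item Otherwise, try all seeds for the next round, computing $m_{\ell+1}$ for each as in step 1. Store the first seed with $m_{\ell+1}\leq m_\ell/F$. If there is none, reject.
\end{enumerate}
By Lemma~\ref{lem:shrink}, each $G_\ell$ is in $\cP$ exactly when $G_0$ is, and step 3 never rejects a graph in $\cP$. So the answer is correct.

As $m_0\leq(n+1)^2$, there are $O(\log n/\log F)=O(\log n/\log\log n)$ rounds. The seeds therefore take $O(\log n)$ bits in total, and by Lemma~\ref{lem:routines} so do the frames. The pointer, the scratch area and the counters of the main loop take $O(\log n)$ bits each. The words, the register and the final graph take $F^{O(1)}$ bits. Another $f(\kappa)$ bits suffice to compute the constants and to handle small $n$. This proves Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:main}.\qed

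\section{Graphs of bounded treewidth}\label{sec:tw}
\subsection{Proof of Theorem~\ref{thm:mso}}
It suffices to treat sentences on labelled graphs that quantify only over vertices and vertex sets. Edge quantifiers can be removed by subdividing every edge with a specially labelled vertex, which keeps the treewidth at most $\max(k,2)$.

Write $C\equiv_qC'$ if two boundaried graphs satisfy the same sentences of quantifier rank at most $q$, with the boundary vertices as constants. We use the following standard facts \cite{Courcelle,CE}.
\begin{itemize}
\item The relation $\equiv_q$ is decided by the $q$-round Ehrenfeucht--Fra\"iss\'e game, in space polynomial in $q$ and the sizes of the graphs.
\item If $C\equiv_qC'$, then $C\oplus D\equiv_qC'\oplus D$, where any vertices of $D$ may be kept as constants.
\item For a given number of constants, $\equiv_q$ has finitely many classes, and sentences defining them can be computed. It is decidable whether a sentence holds in some graph of treewidth at most $k$.
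\end{itemize}
By the last fact, we can compute $c_0$ such that every boundaried graph of treewidth at most $k$ with at most $2k+2$ boundary vertices is $\equiv_q$-equivalent to one with at most $c_0$ vertices. We can also compute a sentence $\tau_k$ expressing that the treewidth is at most $k$, since the excluded minors for this property are computable \cite{LA}.

Let $\cP_{k,\varphi}$ be the class of graphs satisfying $\tau_k\wedge\varphi$, and let $q$ be the quantifier rank of this sentence. These graphs are $K_{k+2}$-minor-free, and (C2) holds by exhaustive evaluation. For (C3), we search for a smallest $C'\equiv_qC$. It remains to bound its size when $C$ has treewidth at most $k$. We use the usual protrusion argument \cite{Meta}.

Take a rooted tree decomposition of $C$ of width at most $k$ in which every node has at most two children. Mark the root and, for each boundary vertex, one node whose bag contains it. Close the marked set under least common ancestors. There are then at most $2(|B|+1)$ marked nodes. Let $Y$ be the union of their bags.

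Deleting the marked nodes leaves at most $4(|B|+1)$ subtrees, each adjacent to at most two marked nodes. These subtrees partition $V(C)\setminus Y$ into sets that each have at most $2k+2$ neighbours, all in $Y$. Replace each set, with its incident edges, by an equivalent boundaried graph on at most $c_0$ vertices. The result is $\equiv_q$-equivalent to $C$ and has at most $(2k+2+4c_0)(|B|+1)$ vertices.

So the family is compressible. We apply Theorem~\ref{thm:general} once with a true sentence, to test the treewidth, and once with $\varphi$.\qed

\subsection{Proof of Corollary~\ref{cor:list}}
As in \cite{BGJ}, a vertex $v$ needs only the first $\deg(v)+1$ colours of its list, and a colour can be specified by its position. So we may assume that all lists have length at most $b$.

Label each vertex by the length of its list. Replace each edge $uv$ with $u<v$ by a path $u,a,a',v$. Give $a'$ a fixed special label, and label $a$ by the set of pairs $(i,j)$ such that the $i$th colour of $u$ equals the $j$th colour of $v$. This graph is computable in space $f(b)+O(\log n)$ and has treewidth at most $\max(k,2)$. A sentence depending only on $b$ says that positions can be chosen for all original vertices while avoiding every recorded pair. Now apply Theorem~\ref{thm:mso}.\qed

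\medskip
The dependence on $b$ cannot be dropped unless $\mathrm{FPT}=\mathrm{W}[1]$. Space $f(k)+O(\log n)$ implies FPT time, and \textsc{List Colouring} is W[1]-hard parameterised by treewidth \cite{Fellows}.

\section{Disjoint paths}\label{sec:paths}
We prove Theorem~\ref{thm:paths} by first removing all large clique minors and then applying Theorem~\ref{thm:main}. Removing clique minors behind small separators is a familiar step \cite{RS13,KPS}. Here we need to do it in a bounded number of rounds. We use the following special case of the results on generic folios in \cite[Sections 5 and 6]{RS13}.

\begin{theorem}[Robertson and Seymour]\label{thm:rs}
For each $j$ there is $a(j)$ with the following property. Let $S$ be a set of $j$ vertices in a graph that has a model of $K_{a(j)}$. Suppose that every vertex set that avoids $S$ and contains a branch set has at least $j$ neighbours. Then there is a model of $K_j$ with one vertex of $S$ in each branch set.
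\end{theorem}

Let $X$ be the set of the $2k$ terminals. The \emph{order} of $Q\subseteq V(G)\setminus X$ is $\lambda(Q)=|N(Q)|$. Counting the contribution of each vertex gives
\begin{align}
\lambda(A)+\lambda(B)&\geq\lambda(A\cap B)+\lambda(A\cup B),\label{eq:sub}\\
\lambda(A)+\lambda(B)&\geq\lambda(A\setminus N[B])+\lambda(B\setminus N[A]).\label{eq:posi}
\end{align}
Put $h_{-1}=0$ and $h_j=h_{j-1}+a(j)+2j+1$. Call an instance \emph{$j$-clean} if no set of order at most $j$ contains a model of $K_{h_j}$. Every instance is $(-1)$-clean.

\begin{lemma}\label{lem:clean}
For fixed $j\geq0$, a $(j-1)$-clean instance can be turned into an equivalent $j$-clean instance in logarithmic space.
\end{lemma}
\begin{proof}
In this proof, a model means a model of $K_{h_j}$ in $G-X$. A set $Q$ \emph{holds} a model if it contains one of its branch sets. It then contains all branch sets that avoid $N(Q)$. As the instance is $(j-1)$-clean, every set holding a model has order at least $j$. Two sets of order $j$ holding the same model share a branch set, since $h_j>2j$. By \eqref{eq:sub}, their intersection and their union also have order $j$ and hold the model.

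Let $Q_1,Q_2,\dots$ be the maximal connected sets of order $j$ that contain a model, and put
\[
Q'_i=Q_i\setminus\bigcup_{i'\neq i}N[Q_{i'}].
\]
These new sets are pairwise disjoint and non-adjacent. Let $\cM$ be any model contained in $Q_i$, and let $i'\neq i$. Then $Q_{i'}$ does not hold $\cM$, for otherwise $Q_i\cup Q_{i'}$ would contradict maximality. Hence $Q_i\setminus N[Q_{i'}]$ holds $\cM$. Symmetrically, $Q_{i'}\setminus N[Q_i]$ holds a model, so both sets have order exactly $j$ by \eqref{eq:posi}. Taking intersections, we find that $Q'_i$ has order $j$ and holds every model contained in $Q_i$.

At least $h_j-j\geq a(j)$ branch sets of $\cM$ lie in $Q'_i$, and every subset of $Q'_i$ containing one of them has order at least $j$. By Theorem~\ref{thm:rs}, the graph $G[N[Q'_i]]$ has a model of $K_j$ with one vertex of $N(Q'_i)$ in each branch set.

Delete every $Q'_i$ and make $N(Q'_i)$ a clique. The new graph is a minor of $G$ in which each surviving vertex lies in its own branch set, so disjoint paths in it lift to $G$. Conversely, a subpath through $Q'_i$ can be replaced by one of the new edges. The two instances are thus equivalent.

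Suppose that a set $Q$ of order at most $j$ in the new graph contains a model. Add to $Q$ every deleted set that has a neighbour in $Q$. The resulting set has order at most $j$ in $G$, because each $N(Q'_i)$ was made a clique. It contains a lift of the model, and every branch set of this lift includes a surviving vertex. The lift is contained in some $Q_i$, so one of its branch sets lies inside the deleted set $Q'_i$. This is a contradiction, and hence the new instance is $j$-clean.

Finally, a connected set of order $j$ is a component of $G-S$ for a set $S$ of size $j$, so it is described by $j+1$ vertices. We test membership and inclusion for such sets by Reingold's algorithm \cite{Reingold}, and we test whether they contain a model by Theorem~\ref{thm:main}. This gives the new graph in logarithmic space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Apply Lemma~\ref{lem:clean} for $j=0,\dots,2k$. This is a bounded composition of logspace computations. In the resulting graph $G$, the set $V(G)\setminus X$ has order at most $2k$. So $G$ is $K_h$-minor-free for $h=h_{2k}+2k$.

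Obtain $G^*$ by attaching cliques with $h+1,\dots,h+2k$ vertices, one to each terminal, so that each clique meets $G$ only in its terminal. Let $H$ consist of disjoint copies of these cliques and, for each $i$, an edge between the copies of $s_i$ and $t_i$. If the desired paths exist, then $H$ is a minor of $G^*$.

Conversely, take a model of $H$ in $G^*$. The model of each clique of $H$ restricts to a model in one block of $G^*$, and this block must be an attached clique. Going from the largest clique to the smallest, we see that each uses all vertices of the attached clique of its own size, one in each branch set. The branch sets that avoid the terminal are then single vertices with no neighbours outside this clique. So the additional edges of $H$ join the branch sets containing $s_i$ and $t_i$, and these yield the disjoint paths. As $H$ depends only on $k$, Theorem~\ref{thm:main} completes the proof.
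\end{proof}

\section{Conclusion}\label{sec:concl}
We have shown that repeated replacement of small pieces can be carried out in logarithmic space on graphs with an excluded minor. The property being tested enters only through the existence of equivalent pieces of size linear in their boundary, which can be found by exhaustive search.

Our method says nothing about \textsc{List Colouring} with unbounded lists and degrees, where such pieces are not available. In particular, the following question from \cite{BGJ} remains open.

\begin{question}
Is \textsc{List Colouring} on graphs of treewidth two in $\mathrm{NSPACE}(o(\log^2n))$?
\end{question}

The proof of Lemma~\ref{lem:clean} stores entire separators, so the constant in Theorem~\ref{thm:paths} depends on $k$.

\begin{question}
Can \textsc{Disjoint Paths} with $k$ pairs of terminals be solved in space $f(k)+O(\log n)$?
\end{question}

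Finally, our replacements preserve a fixed property of the graph but not its isomorphism type.

\begin{question}
Is isomorphism of $H$-minor-free graphs in \textup{L} for every fixed $H$?
\end{question}

\end{document}
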